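# The Canham–Helfrich problem for embedded surfaces: existence and $C^2$ regularity in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize the Helfrich energy among embedded closed surfaces in $\mathbb R^3$ of prescribed genus, area and volume. The spontaneous curvature is arbitrary and there is no energy threshold. Every minimizing sequence subconverges, without loss of energy, to an unbranched immersed surface of class $C^2\cap W^{3,2}$ that may touch itself but does not cross itself. If it does not touch itself, it is a smooth embedded minimizer of exactly the prescribed genus.

## 1. Introduction

For a closed embedded surface $S\subset\mathbb R^3$, let $\nu$ be the inner normal, $\mathrm{II}$ the second fundamental form and $H$ its trace, so that $H=2$ on the unit sphere. Let $A$ and $V$ denote area and enclosed volume, and put
$$E(S)=\frac14\int_S(H-H_0)^2,\qquad W(S)=\frac14\int_S H^2 .$$
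Fix $H_0\in\mathbb R$, an integer $g\ge0$, and $a,v>0$ with $a^3>36\pi v^2$. Let $\mathcal S$ be the class of smooth closed connected embedded surfaces of genus $g$. The Canham–Helfrich problem is
$$m=\inf_{\mathcal M}E,\qquad \mathcal M=\{S\in\mathcal S: A(S)=a,\ V(S)=v\}.$$
The class $\mathcal M$ is nonempty: add small handles to a sphere, stretch, and rescale. The infimum need not be attained in $\mathcal M$, since minimizing sequences can converge to two touching spheres [RS, Example 1.2]. The question is therefore what the limits are and how regular they are.

### Previous results

- For $H_0=0$, smooth embedded minimizers exist in every genus [Sy, KMR, MS2, Sc1, KM].
- For general $H_0$ and $g=0$, Mondino and Scharrer [MS1] minimized among *immersions*. Their minimizers are bubble trees, which are allowed to branch and to cross themselves. Röger and Rupp [RR] proved that these are $W^{3,p}$, $p<2$, across branch points.
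- For *immersions* of any genus, Eichmann [E] obtained a varifold limit made of $C^{1,\alpha}\cap W^{2,2}$ graphs away from finitely many points. He left the case of embeddings open.
- For embeddings, smooth minimizers exist if the infimum is below a Li–Yau threshold $8\pi+\Gamma(H_0,a,v)$, which excludes self-contact. This is due to Rupp and Scharrer [RS] for $g=0$, and to Scharrer [Sc2] for genus *at most* $g$.
- Without a threshold, there are existence and lower semicontinuity results in classes of varifolds [BLS, Sc2].

To my knowledge, there was no regularity theory for the embedded problem in the presence of self-contact.

### The result

Let $\Sigma$ be a closed surface, possibly disconnected, and let $g(\Sigma)$ be the sum of the genera of its components. The inner normal of a disconnected embedded surface refers to the bounded open set that it bounds and that lies locally on one side of it.

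**Definition.** A *touching surface* is a $C^1$ immersion $F:\Sigma\to\mathbb R^3$ with a unit normal $\nu$ such that

- $F$ is locally on $\Sigma$ the graph of a $C^1\cap W^{2,2}$ function, and
- $F$ is a $C^1$ limit of embeddings whose inner normals converge to $\nu$.

We compute $E$, $A$ and $V=-\frac13\int F\cdot\nu$ on $\Sigma$. A touching surface is *admissible* if $A(F)=a$, $V(F)=v$, and

> **(T)** $F(\Sigma)$ is connected, $g(\Sigma)\le g$, and $g(\Sigma)=g$ if $F$ is injective.

We write $[F]$ for the oriented varifold of $F$, that is, the push-forward of area under $(F,\nu):\Sigma\to\mathbb R^3\times\mathbb S^2$.

**Theorem.** *For all $g,H_0,a,v$ as above, the following hold.*

**(a)** *For every admissible $F$ there are $S_j\in\mathcal M$ with $[S_j]\to[F]$ and $E(S_j)\to E(F)$. In particular $E(F)\ge m$.*

**(b)** *Every minimizing sequence in $\mathcal M$ has, after translations, a subsequence that converges as oriented varifolds and in Hausdorff distance to an admissible $F$ with $E(F)=m$.*

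**(c)** *Every admissible $F$ with $E(F)=m$ is, near every point of $\Sigma$, the graph of a function in $C^2\cap W^{3,2}$. It is smooth away from its points of self-contact.*

Thus self-contact is the only obstruction to a classical solution. There are no branch points, and the curvature of each sheet is continuous even where necks have closed. I do not claim that $C^2\cap W^{3,2}$ is optimal.

### Method and credit

The starting point is the idea used by Röger and Rupp [RR] for a membrane in a fixed container. A one-sided constraint produces a measure-valued multiplier, exceptional points add only Dirac masses, and the equation with measure data still has a regularity theory. Here the obstacle is the unknown surface itself, and any number of sheets may be in contact. We show that attractive Dirac masses are ruled out by reopening necks. A convexity argument in the sheet index then shows that all contact measures have continuous potentials. This extends the one-plate arguments of Frehse [F] and Caffarelli–Friedman [CF].

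The existence proof uses Simon's comparison method [Si], with order-preserving competitors and a selection principle in the spirit of [CL]. Correcting constraints by ambient maps goes back to [Sy], catenoidal necks between close sheets appear in [MR], and our handle construction adapts [BK].

## 2. Preliminaries

We write $B_r\subset\mathbb R^3$ for balls and $D_r\subset\mathbb R^2$ for discs. Fix a radial $\eta\in C_c^\infty(D_1;[0,1])$ equal to $1$ near $\overline{D_{1/2}}$, and put $\eta_r=\eta(\cdot/r)$. Varifolds are compared in the bounded Lipschitz distance $\mathbf d$.

We have $W\le2E+\frac12H_0^2A$ and, by Gauss–Bonnet, $\int|\mathrm{II}|^2=4W-4\pi\chi$. For $S\in\mathcal S$, Simon's monotonicity formula [Si, §1] gives
$$\operatorname{diam}S\le C\sqrt{AW},\qquad A(S\cap B_r(p))\le CWr^2,\qquad \int_S\frac{((x-p)\cdot\nu)^2}{|x-p|^4}\le CW. \tag{1}$$
It also gives $r^{-2}A(S\cap B_r(p))+W(S\cap B_r(p))\ge c>0$ for $p\in S$.

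Call $\mathbf V$ a *limit configuration* if $\mathbf V=\lim[S_k]$ for some $S_k\in\mathcal S$ in a fixed ball, with bounded energy, $A(S_k)\to a$ and $V(S_k)\to v$. The enclosed regions converge in $L^1$ to a set $\Omega$. Let $K\subset\mathbb R^3$ be the support of the mass of $\mathbf V$. Then $K$ is connected and $S_k\to K$ in Hausdorff distance. Indeed, any Hausdorff limit is a nondegenerate continuum, and by the lower bound above all but finitely many of its points lie in $K$.

**Charts.** Let $F$ be a touching surface and $p\in F(\Sigma)$. Transversal intersections persist under $C^1$ perturbation, so all sheets through $p$ have the same tangent plane. Take $p=0$ and this plane horizontal. In a small cylinder, $F$ consists of graphs
$$u_1\le\dots\le u_N,\qquad u_i(0)=0,\quad\nabla u_i(0)=0,$$
with alternating normals. We label the sheets by the order $u_1^j<\dots<u_N^j$ along a subsequence of the approximating embeddings.

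**Ordered replacement.** Replace the $u_i$ by ordered $C^1\cap W^{2,2}$ graphs $\tilde u_i$ in the cylinder that agree with $u_i$ outside a compact set. The result is again a touching surface. It is approximated by the strictly ordered graphs
$$(1-\zeta)u_i^j+\zeta\,(\tilde u_i+i/j), \tag{2}$$
where $\zeta$ is a cutoff equal to $1$ on that compact set.

**Lemma 1.** *If a touching surface $F$ satisfies (T), there are $S_j\in\mathcal S$ in a fixed ball with $[S_j]\to[F]$ and $E(S_j)\to E(F)$.*

*Proof.* We may take the approximating embeddings smooth. Apply (2) with $\tilde u_i$ the mollification of $u_i$ at scale $1/j$ by a nonnegative kernel. This preserves order. The convergence becomes strong in $W^{2,2}$ where $\zeta=1$, and it stays strong wherever it was strong before. After finitely many charts we have smooth embeddings converging in $C^1\cap W^{2,2}$. This suffices if $F$ is injective.

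Otherwise, choose a finite nonempty set of multiple points whose sheets link all components of $\Sigma$. At each of them replace $u_i$ by $(1-\eta_r)u_i$. The change tends to zero in $C^1\cap W^{2,2}$, since
$$\|D^2(\eta_ru_i)\|_{L^2}\le\|D^2u_i\|_{L^2(D_r)}+C\sup_{D_r}|\nabla u_i|.$$
So we may assume that the sheets are flat near these points. By (2), the approximating sheets may be taken parallel there, at distance $1/j$.

Over any small disc of radius $\rho$ in this region, two consecutive sheets can be joined as follows. Measure height from their midplane and use the graphs
$$\pm\Big(\eta_\rho\,\varepsilon\operatorname{arcosh}(|x|/\varepsilon)+\frac{1-\eta_\rho}{2j}\Big),\quad |x|\ge\varepsilon,\qquad\text{where }\ \varepsilon\operatorname{arcosh}(\rho/\varepsilon)=\frac1{2j}.$$
We take the solution $\varepsilon$ that tends to $0$. This neck lies between the two sheets, has $\|H\|_{L^2}=O(\varepsilon)$, and changes the varifold by $o(1)$. If $\Sigma$ has $c$ components, insert $c-1$ necks to connect them and $g-g(\Sigma)$ further necks, over disjoint discs. ∎

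## 3. Removing the constraints

**Lemma 2.** *Let $\mathbf V$ be a limit configuration whose support $K$ is not contained in a round sphere, and let $E_0\ge m$. There are $\Lambda>0$ and an open neighbourhood $\mathcal U$ of $\mathbf V$ with the following property. If $S\in\mathcal S$, $[S]\in\mathcal U$ and $E(S)\le E_0$, then there is an ambient map $\Psi$ with $\Psi(S)\in\mathcal M$ and*
$$E(\Psi(S))\le G(S):=E(S)+\Lambda\big(|A(S)-a|+|V(S)-v|\big).$$
*Moreover $\Psi\to\mathrm{id}$ in $C^2$ as $[S]\to\mathbf V$.*

*Proof.* By (1), all these $S$ lie in a fixed ball. Put $J=3\log(A/a)-2\log(V/v)$. For a smooth family $\Phi_s$ of embeddings of this ball with $\Phi_0=\mathrm{id}$, let $j_S(s)=J(\Phi_sS)$. As $[S]\to\mathbf V$, the functions $j_S$ converge in $C^2$ to a function $j$ with $j(0)=0$.

*Claim.* Either some family has $j'(0)\ne0$, or there are families with each strict sign of $j''(0)$.

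Suppose $j'(0)=0$ for all families. Take $\Phi_s=e^{sX}$ with $X=\operatorname{diag}(1,1,-2)$. Volume is preserved, so $A'(0)=0$, and
$$A''(0)=\int\big(2|X\nu|^2-(\nu\cdot X\nu)^2\big)\,d\mathbf V>0.$$
Hence $j''(0)>0$.

For the other sign, put the origin at the barycentre of $\mathbf V$. Consider the Möbius maps $x\mapsto\lambda_b(x)(x+|x|^2b)$, with conformal factor $\lambda_b=(1+2b\cdot x+|b|^2|x|^2)^{-1}$. The transformed area and volume are $\int\lambda_b^2\,d\mathbf V$ and $\int_\Omega\lambda_b^3$. At $b=0$ the first has zero gradient, and hence so does the second. Therefore
$$\Delta_bJ|_{b=0}=\frac{36}a\int|x|^2d\mathbf V-\frac{60}v\int_\Omega|x|^2 .$$
Stationarity of $J$ along the field $|x|^2x$ reads
$$\frac6a\int(|x|^2+|x^\top|^2)\,d\mathbf V=\frac{10}v\int_\Omega|x|^2 .$$
Thus $\Delta_bJ|_{b=0}=-\frac{36}a\int|x^\top|^2d\mathbf V$.

It remains to see that this integral is nonzero. Suppose it vanishes. Since $K$ is connected and not in a sphere, there are arbitrarily many smooth radial functions $\varphi$ with disjoint supports, none vanishing identically on $K$. The Michael–Simon inequality on $S_k$ gives
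$$\|\varphi\|_{L^2}\le C\|\nabla^{S_k}\varphi\|_{L^1}+C\|H\|_{L^2(\operatorname{spt}\varphi)}\|\varphi\|_{L^2}.$$
The first term on the right tends to zero. So each support carries a universal amount of Willmore energy, which contradicts the energy bound. This proves the claim.

Let $e_S(s)$ be the energy of $\Phi_sS$ after rescaling to area $a$. The mean curvature of $\Phi_sS$ is affine in $\mathrm{II}_S$ with smooth coefficients. Hence $|e_S'|+|e_S''|\le C$ for small $s$. Also
$$e_S(0)\le E(S)+C|A-a|,\qquad |j_S(0)|\le C(|A-a|+|V-v|).$$
If $j'(0)\neq0$, then $j_S$ has a zero with $|s|\le C|j_S(0)|$, and we use it.

Otherwise suppose $j_S(0)>0$, and choose a family with $j''(0)<0$. For $[S]$ near $\mathbf V$, the function $j_S$ has small zeros $s_-<0<s_+$. For a fixed large $C'$, the function $e_S+C'j_S$ is concave. Hence
$$\min_\pm e_S(s_\pm)\le e_S(0)+C'j_S(0).$$
If $j_S(0)<0$, use $-j_S$ and the other family. In all cases the zeros tend to $0$ as $[S]\to\mathbf V$. ∎

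It follows that $G(S)\ge m$ for all $S\in\mathcal S$ with $[S]\in\mathcal U$; this is trivial if $E(S)>E_0$. By Lemma 1,
$$G(F')\ge m\quad\text{for every touching surface $F'$ satisfying (T) with }[F']\in\mathcal U. \tag{3}$$

### Proof of (a)

If $F(\Sigma)$ is not a round sphere, combine Lemmas 1 and 2.

Otherwise $F$ consists of $N$ copies of a sphere with alternating normals. Since $v>0$ and $a^3>36\pi v^2$, the number $N$ is odd and at least $3$. Let $\varphi\ge0$ be a bump function. Push the outermost copy outwards by $s\varphi$ and the innermost copy inwards by $t\varphi$. At $s=t=0$,
$$\partial_sJ=-\partial_tJ=\frac2v\Big(\frac1N-1\Big)\int\varphi\ne0 .$$
So $J=0$ along a curve $t=s+o(s)$. After rescaling, we obtain admissible surfaces with nonspherical image that converge smoothly to $F$. Apply the first case to them. ∎

### Proof of (b) when the limit lies in a sphere

By (1), a translated minimizing sequence $S_k$ subconverges to a limit configuration $\mathbf V$. Suppose $K\subset\partial B_R$. Then $\Omega=B_R$, since $v>0$.

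Put $n=-x/|x|$. By Hutchinson's compactness theorem [H, Theorem 3.1], $\mathbf V$ is the sphere with integer multiplicities $\theta_\pm$ for the normals $\pm n$. The divergence theorem gives $\theta_+-\theta_-=1$. For fields $X$ tangent to the sphere,
$$\int_{S_k}\operatorname{div}_{S_k}X=-\int_{S_k}H\,\nu\cdot X\to0.$$
So $\theta_++\theta_-$ is a constant odd integer $N$. Thus $\mathbf V=[F]$ for the admissible surface made of $N$ alternating copies of the sphere.

The identity $2A=-\int H\,\nu\cdot x$ and Cauchy–Schwarz give $\liminf W(S_k)\ge a/R^2=W(F)$. Since $\|n^\top\|_{L^2(S_k)}\to0$ and $\|\mathrm{II}\|_{L^2}$ is bounded,
$$\int_{S_k}H=\int_{S_k}H(\nu\cdot n)^2+o(1)=-\int_{S_k}\operatorname{div}_{S_k}\big((\nu\cdot n)n\big)+o(1)=\frac2R\int_{S_k}\nu\cdot n+o(1).$$
The limit is $8\pi R=\int_FH$. Hence $E(F)\le m$, and (a) gives equality. ∎

In Sections 4 and 5, $\mathbf V$ is the limit of a minimizing sequence and $K$ is not contained in a sphere.

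## 4. A minimizing sequence with uniform estimates

Choose $\Lambda'$ so that $\Lambda'\mathbf d(\cdot,\mathbf V)\ge m+1$ outside $\mathcal U$. On $\mathcal S$ define
$$G_\epsilon(S)=G(S)+\epsilon\int_S|\mathrm{II}|^4+\Lambda'\mathbf d([S],\mathbf V).$$
Then $G_\epsilon\ge m$. Testing with the given sequence shows $\inf G_\epsilon\to m$ as $\epsilon\to0$. Pick $S_\epsilon\in\mathcal S$ with $G_\epsilon(S_\epsilon)\le\inf G_\epsilon+\epsilon$. Then
$$[S_\epsilon]\to\mathbf V,\qquad E(S_\epsilon)\to m,\qquad\epsilon\int_{S_\epsilon}|\mathrm{II}|^4\to0 .$$

Write $S=S_\epsilon$ and $e=|\mathrm{II}|^2+\epsilon|\mathrm{II}|^4$. Constants below are independent of small $\epsilon$. Suppose $S'\in\mathcal S$ agrees with $S$ outside a cylinder $Z$ of size $s\le1$, and $A(S'\cap Z)\le Cs^2$. Near-minimality, Gauss–Bonnet and Young's inequality give
$$\int_{S\cap Z}e\le C\int_{S'\cap Z}e+C(s^2+\epsilon). \tag{4}$$

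Call a ball *flat* if any two unoriented tangent planes of $S$ in it make an angle at most $\theta$. The small constant $\theta$ is fixed in the next proof. In a flat ball, $S$ is a union of disjoint graphs over one plane.

**Proposition 3.** *There are $\delta_0,c,\alpha>0$ such that the following holds. If $R\le\delta_0$ and $\delta:=\int_{S\cap B_R(x_0)}e\le\delta_0$, then $B_{4cR}(x_0)$ is flat, and on each sheet in $B_{cR}(x_0)$,*
$$R^\alpha[\nu]_{C^\alpha}\le C(\delta+R^{1/2})^{1/2}.$$

*Proof. Step 1: an ordered competitor.* Suppose $B_{4s}(y)$ is flat, and take $y=0$. The sheets meeting $D_s\times[-\frac52s,\frac52s]$ are graphs over $D_s$ of slope at most $2\theta$. By (1) there are at most $N_0$ of them, with $N_0$ fixed. For small $\theta$, choose $h_\pm\in[s,2s]$ so that all sheets stay at distance at least $s/(4N_0)$ from the top and bottom of $Z=D_s\times(-h_-,h_+)$.

Let $u_1<\dots<u_N$ be the sheets in $Z$, and put $\mathcal A=D_s\setminus D_{s/2}$. Let $\ell_i$ be the affine function such that $u_i-\ell_i$ and its gradient have mean zero on $\mathcal A$. By the Poincaré and Sobolev inequalities,
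$$\omega:=\max_i\|u_i-\ell_i\|_{L^\infty(\mathcal A)}\le Cs\sum_i\|D^2u_i\|_{L^2(\mathcal A)} .$$
The affine function $\ell_{i+1}-\ell_i$ exceeds $-2\omega$ on $\mathcal A$, and hence on $D_s$. Therefore the functions
$$\tilde u_i=(1-\eta_s)u_i+\eta_s(\ell_i+2i\omega)$$
are strictly ordered. They satisfy $s^{-1}|\tilde u_i-u_i|+|\nabla\tilde u_i|\le CN_0\theta$. For $\theta=\theta(N_0)$ small, they stay in $Z$ and define a surface $S'\in\mathcal S$. By Poincaré,
$$\int_{D_s}|D^2\tilde u_i|^q\le C\sum_j\int_{\mathcal A}|D^2u_j|^q\qquad(q=2,4).$$
With $\phi(s)=\int_{S\cap B_s(y)}e$, inequality (4) gives
$$\phi(s/2)\le C\big(\phi(3s)-\phi(s/2)\big)+C(s^2+\epsilon). \tag{5}$$

*Step 2: decay in a flat ball.* Let $B_r(x)$ be flat, with $r\le1$, and let $y\in B_{r/2}(x)$. For $\epsilon\le s\le r/8$, (5) gives $\phi(s/2)\le\vartheta\phi(3s)+Cs$ with a fixed $\vartheta<1$, which we iterate. For $s\le\epsilon$, Hölder's inequality gives
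$$\int_{B_s(y)}|\mathrm{II}|^2\le Cs\epsilon^{-1/2}\le Cs^{1/2}.$$
Hence, for some $\alpha\in(0,\frac14]$ and all $s\le r/2$,
$$\int_{B_s(y)}|\mathrm{II}|^2\le C(s/r)^{2\alpha}\Big(\int_{B_r(x)}e+r^{1/2}\Big).$$
By Morrey's Dirichlet growth theorem, on each sheet in $B_{r/4}(x)$,
$$r^\alpha[\nu]_{C^\alpha}\le C\Big(\int_{B_r(x)}e+r^{1/2}\Big)^{1/2}. \tag{6}$$

*Step 3: flatness.* Let $\varrho(x)$ be the largest $r\le1$ such that $B_r(x)$ is flat. This function is positive and continuous. Suppose $\varrho(x_0)<R/L$, with $L$ large. Let $x$ maximize $(R-|x-x_0|)/\varrho(x)$ on $\overline{B_R(x_0)}$, and put $r=\varrho(x)$. Then $B_{Lr}(x)\subset B_R(x_0)$, and $\varrho\ge r/2$ on $B_{Lr/2}(x)$.

By (6), $\nu$ varies by at most $CL\delta_0^{1/4}$ along any curve in $S$ of length at most $Lr/4$ that starts in $B_{2r}(x)$. So through each $y\in S\cap B_{2r}(x)$ passes a graph of slope at most $CL\delta_0^{1/4}$ over the disc of radius $Lr/8$ in $T_yS$.

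Since $B_{2r}(x)$ is not flat, two of these discs make an angle greater than $\theta$. For $L=L(\theta)$ large they cross, and for $\delta_0=\delta_0(L)$ small so do the graphs. This contradicts embeddedness. Hence $\varrho(x_0)\ge R/L$, and (6) finishes the proof. ∎

## 5. The limit surface: proof of (b)

From now on $S_k=S_{\epsilon_k}$, where $\epsilon_k\to0$ is chosen so that the measures $e\,dA$ converge. Let $\mathcal P\subset K$ be the finite set of atoms of the limit measure with mass at least $\delta_0/2$.

Off $\mathcal P$, Proposition 3 represents $S_k$ locally by ordered graphs bounded in $C^{1,\alpha}\cap W^{2,2}$. Take a locally finite cover and pass to a diagonal subsequence. We may assume that the number of graphs and their overlaps are independent of $k$, and that the graphs converge in $C^1$ and weakly in $W^{2,2}$.

As in [L], the limit graphs glue to a proper immersion $F:\Sigma^\circ\to\mathbb R^3\setminus\mathcal P$. On compact sets it is a $C^1$ limit of parametrizations of $S_k$. By (1) and weak lower semicontinuity,
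$$[F]=\mathbf V,\qquad G(F)=E(F)\le m,\qquad\int_F|\mathrm{II}|^2<\infty .$$

### 5.1. Filling the punctures

Let $p\in\mathcal P$, and take $p=0$. The limit measure of $B_r\setminus\{0\}$ tends to zero with $r$. By Proposition 3, the rescalings $F/r$ therefore subconverge in $C^1_{\rm loc}(\mathbb R^3\setminus\{0\})$ to a union of planes with multiplicity. This union is nonempty because $K$ is connected. By the last bound in (1), every plane passes through $0$. Two distinct planes would force $S_k$ to cross itself. So there is only one plane.

Consequently, for small $r$ and large $k$, the part of $S_k$ in $B_{4r}\setminus B_{r/4}$ is a finite covering of an annulus in a plane $T_r$. Since $S_k$ is embedded, its sheets are ordered by height and the covering is trivial. Hence in this shell $F$ consists of graphs $u_1\le\dots\le u_N$ over $T_r$, with
$$r^{-1}|u_i|+|\nabla u_i|\to0\qquad(r\to0). \tag{7}$$
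So $\Sigma^\circ$ has $N$ annular ends at $p$. Adding a point to each end gives a closed surface $\Sigma$. The map $F$ extends continuously to $\Sigma$, with image $K$. Since $\Sigma$ minus some discs embeds in $S_k$, we have $g(\Sigma)\le g$.

Define $\ell_i$ as in Section 4, on $\mathcal A=D_r\setminus D_{r/2}\subset T_r$, and let $\ell=\ell_1-\ell_1(0)$. Replace the part of $F$ in $Z_r=D_r\times(-r,r)$ by the graphs of
$$(1-\eta_r)u_i+\eta_r\ell .$$
Do this at every point of $\mathcal P$, possibly with different radii, and call the result $F_r$. The same operation on $S_k$, with $\ell+i/k$ in place of $\ell$, shows that $F_r$ is a touching surface. Its image is connected, since all sheets at $p$ still pass through $p$.

**Lemma 4.** *For small $r$,*
$$\int_{F_r\cap Z_r}|\mathrm{II}|^2\le\frac Cr\int_{F^{-1}(B_{2r})}|F|\,|\mathrm{II}|^2. \tag{8}$$

*Proof.* Put $\omega^2=\sum_i\int_{\mathcal A}|D^2u_i|^2$ and $\gamma=\max_i|\ell_i(0)|/r$. Since $\ell_{i+1}-\ell_i\ge-Cr\omega$ on $D_r$, we have $|\nabla(\ell_{i+1}-\ell_i)|\le C(\omega+\gamma)$. So the left side of (8) is at most $C(\omega^2+\gamma^2)$.

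Let $f=F\cdot\nu$. We have $\ell_i(0)=\ell_i-x\cdot\nabla\ell_i$ and $|u_i-x\cdot\nabla u_i|\le2|f|$. Hence
$$\gamma^2\le C\omega^2+\frac Cr\int_{F^{-1}(B_{2r})}\frac{f^2}{|F|^3},$$
and the last integral is finite because $|f|\le|F|$.

By (7), $\operatorname{div}_\Sigma(F/|F|^3)\le-\frac12|F|^{-3}$ near $p$. Apply the divergence theorem to $f^2F/|F|^3$ on $\{\rho<|F|<2r\}$. The outer flux is nonnegative and the inner flux is $O(\rho)$. Since $|\nabla f|\le|F||\mathrm{II}|$, we obtain
$$\int\frac{f^2}{|F|^3}\le C\int\frac{|f|\,|\mathrm{II}|}{|F|},\qquad\text{and so}\qquad\int\frac{f^2}{|F|^3}\le C\int|F|\,|\mathrm{II}|^2,$$
with all integrals over $F^{-1}(B_{2r})$. Finally, $\omega^2$ is also bounded by the right side of (8). ∎

In particular, $G(F_r)\to G(F)$ and $[F_r]\to\mathbf V$ as the radii tend to zero.

### 5.2. No loss of genus without contact

We use two known facts [Si, BK]. First, the infimum $\beta_h$ of $W$ over closed orientable surfaces of genus $h$ is attained by a smooth embedded surface. Second, inverting a closed embedded surface at one of its points lowers $W$ by $4\pi$.

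**Lemma 5.** *If $F:\Sigma\to\mathbb R^3$ is injective, then $g(\Sigma)=g$.*

*Proof.* Here $\Sigma$ is connected, and $N=1$ at each $p\in\mathcal P$. Along a subsequence, $S_k\cap Z_r(p)$ has one boundary circle and a fixed genus $h_p$, and $\sum h_p=g-g(\Sigma)$.

Cut this piece off to the plane $T_r$ in the surrounding annulus. This costs Willmore energy $o(1)$ as first $k\to\infty$ and then $r\to0$. Inverting at a point off the resulting surface gives a smooth closed surface of genus $h_p$. Since $E$ and $W$ differ by $O(r)$ on $S_k\cap Z_r(p)$, we get
$$m\ge E(F)+\sum_p(\beta_{h_p}-4\pi). \tag{9}$$

We show below that, for $h\ge1$, a small local modification of $F$ adds $h$ handles while increasing $G$ by strictly less than $\beta_h-4\pi$. If some $h_p>0$, make these modifications at distinct places away from $\mathcal P$, and fill the punctures with very small radii. The result is embedded, has genus $g$, and has $G<m$ by (9). This contradicts (3).

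*The point on $F$.* Suppose $F$ were umbilic almost everywhere. In a graph chart, the horizontal part of $\nu$ would have gradient $-\kappa I$, which forces $\kappa$ to be constant. Then $K$ would be a sphere.

So there is a set of positive measure of non-umbilic $L^2$-Lebesgue points of $\mathrm{II}$. Near such a point, write $F$ as a graph $q$ over the tangent plane, with $\nu$ pointing up. In suitable polar coordinates,
$$t^{-2}q(ty)\to q_2(y)=|y|^2(\kappa+b'\cos2\vartheta)\quad\text{in }W^{2,2}_{\rm loc},\qquad b'\ne0 .$$

*The handles.* Invert a genus $h$ Willmore minimizer at a non-umbilic point. This gives a complete embedded surface $M$ with $W(M)=\beta_h-4\pi$. By Taylor expansion, after a rigid motion its end is a graph
$$f=f_0+O(|x|^{-1}),\qquad f_0=b\cos2\vartheta,\quad b\ne0,$$
with the corresponding bounds on derivatives. Orient $M$ by the normal pointing up at infinity.

We have $\Delta f_0=-4b|x|^{-2}\cos2\vartheta$, which has mean zero on circles. So $\mathcal T=\lim_{\rho\to\infty}\int_{M\cap\{|x|<\rho\}}H$ exists. Reflection in the horizontal plane changes the sign of $\mathcal T$. Rotation by $\pi/2$ changes the sign of $b$ and preserves $\mathcal T$. We may thus assume
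$$H_0\mathcal T\ge0,\qquad bb'>0 .$$

*Gluing.* Fix a large $R$. For small $t$, use $t^2M$ over $|x|\le t/(2R)$, and outside use the graph of
$$u_t(x)=\eta_{Rt}(x)\,t^2f(x/t^2)+(1-\eta_{t/R}(x))\,q(x).$$
Let $\mathcal A=\{1/(2R)<|y|<R\}$. The slope of $u_t$ tends to zero on $t\mathcal A$, and
$$t^{-2}u_t(ty)\to w=\eta_Rf_0+(1-\eta_{1/R})q_2\quad\text{in }W^{2,2}(\mathcal A).$$
Area and volume change by $o(t^2)$. For graphs, $H=\Delta u+O(|\nabla u|^2|D^2u|)$. Since $\int_{\mathcal A}\Delta w=\int_{D_R}\Delta q_2$, the integral $\int H$ changes by $t^2(\mathcal T+o(1))$. The Willmore energy changes by $\beta_h-4\pi+\frac14t^2(I_R+o(1))$, where
$$I_R=\int_{\mathcal A}|\Delta w|^2-\int_{|y|>1/(2R)}|\Delta f_0|^2-\int_{D_R}|\Delta q_2|^2 .$$

On expanding $|\Delta w|^2$, the two squares cancel the last two integrals up to $O(R^{-2})$. In the cross term the radial part of $q_2$ drops out. What remains is $\tilde q=(1-\eta_{1/R})b'|y|^2\cos2\vartheta$, which is harmonic outside $D_{1/R}$. Since $\Delta f_0$ is harmonic, Green's formula gives the cross term as
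$$2\int_{D_1}\Delta f_0\,\Delta\tilde q=2\int_{\partial D_1}\big(\Delta f_0\,\partial_r\tilde q-\tilde q\,\partial_r\Delta f_0\big)=-32\pi bb'.$$
Hence $G$ increases by at most
$$\beta_h-4\pi+t^2\Big(-8\pi bb'-\tfrac12H_0\mathcal T+O(R^{-2})+o(1)\Big).$$
This is less than $\beta_h-4\pi$ for $R$ large and then $t$ small. ∎

### 5.3. The punctures are removable

If $F$ is not injective, then neither is $F_r$ for small radii. Together with Lemma 5, this shows that $F_r$ satisfies (T). By (3),
$$G(F_r)\ge m\ge G(F).$$
Letting all radii tend to zero gives $E(F)=m$.

Now fix $p=0$ in $\mathcal P$ and let only the other radii tend to zero. Gauss–Bonnet holds for $F_r$ by smoothing, and for $F$ by (8). Put $\phi(r)=\int_{F^{-1}(B_r)}|\mathrm{II}|^2$. Arguing as for (4) and using (8), we find for $0<\tau\le\frac12$ that
$$\phi(\tau r)\le\phi(r/2)\le C\tau\phi(\tau r)+C\big(\phi(2r)-\phi(\tau r)\big)+Cr^2 .$$
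Choose $\tau$ with $C\tau\le\frac12$. Then $\phi(\tau r)\le\vartheta\phi(2r)+Cr^2$ with $\vartheta<1$. Hence $\phi(r)\le Cr^{2\beta}$ for some $\beta>0$.

By Poincaré, the averages of $\nu$ over the dyadic annuli of an end form a Cauchy sequence. By (7), the oscillation of $\nu$ on these annuli tends to zero. So $\nu$ has a limit on each end, and the planes $T_r$ converge.

Each end projects to the limit plane as a one-sheeted covering of a punctured neighbourhood of $0$. It is therefore the graph of a function that extends to a $C^1$ function with square integrable second derivatives off $0$. Such a function lies in $W^{2,2}$ across $0$.

Finally $F_r\to F$ in $C^1$, so $F$ is a touching surface. It is admissible, and (b) is proved. ∎

## 6. Regularity: proof of (c)

Let $F$ be admissible with $E(F)=m$. If its image is a sphere, there is nothing to prove. Otherwise $[F]$ is a limit configuration by Lemma 1, and (3) holds in a neighbourhood of it. Fix a chart with sheets $u_1\le\dots\le u_N$ through the origin. It suffices to prove regularity near $0$.

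### 6.1. Contact measures

Call $l\in\{1,\dots,N-1\}$ *isolated* if $0$ is an isolated point of $\{u_l=u_{l+1}\}$. Choose a disc $D$ around $0$ so small that

- each isolated pair touches over $\overline D$ only at $0$, and
- each other pair touches somewhere in the chart outside $\overline D$.

Let $\mathcal K$ be the set of $\varphi\in C_c^\infty(D;\mathbb R^N)$ such that the $u_i+t\varphi_i$ are ordered for small $t>0$, and $\varphi_l(0)=\varphi_{l+1}(0)$ for isolated $l$. This is a convex cone. Under such variations all consecutive sheets still touch, so (T) is preserved. By (3),
$$\delta E(\varphi)+\Lambda\big(|\delta A(\varphi)|+|\delta V(\varphi)|\big)\ge0\qquad(\varphi\in\mathcal K).$$
Separate the image of $\mathcal K$ under $(\delta E,\delta A,\delta V)$ from the open convex cone $\{z_1+\Lambda(|z_2|+|z_3|)<0\}$. This gives $\lambda_A,\lambda_V\in\mathbb R$ with
$$\delta(E+\lambda_AA+\lambda_VV)\ge0\quad\text{on }\mathcal K.$$

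Let $\sigma_i\in\mathcal D'(D)$ be the first variation of $E+\lambda_AA+\lambda_VV$ with respect to $u_i$. For $\xi\in\mathbb R^2$ put $\mathsf g=I+\xi\otimes\xi$ and $Q=(1+|\xi|^2)^{1/2}$. A graph has $H=\pm Q^{-1}\mathsf g^{-1}:D^2u$ at $\xi=\nabla u$. Differentiating, and integrating the $H_0$ term by parts, gives
$$\sigma_i(\varphi)=\int\mathsf A(\nabla u_i)[D^2u_i,D^2\varphi]+B_i\cdot\nabla\varphi,\qquad|B_i|\le C(1+|D^2u_i|^2). \tag{10}$$
Here $B_i$ is a smooth function of $(x,\nabla u_i,D^2u_i)$, and
$$\mathsf A(\xi)[X,Y]=\frac{(\mathsf g^{-1}:X)(\mathsf g^{-1}:Y)}{2Q}+\frac12\big(X:Y-\operatorname{tr}X\operatorname{tr}Y\big).$$
The last term is a null Lagrangian. It is included so that $\mathsf A(0)[X,Y]=\frac12X:Y$.

Put $\mu_l=\sum_{i>l}\sigma_i$. Moving all sheets together shows $\mu_0=0$. Thus
$$\sigma_i=\mu_{i-1}-\mu_i,\qquad\mu_0=\mu_N=0. \tag{11}$$
Moving the sheets above $l$ together shows that $\operatorname{spt}\mu_l\subset\{u_l=u_{l+1}\}$. If $l$ is not isolated, these sheets may always be lifted, so $\mu_l$ is a nonnegative measure.

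If $l$ is isolated, then $\mu_l$ is supported at $0$. By (10), $\mu_l(r\varphi(\cdot/r))\to0$ as $r\to0$. As in [RR], this excludes derivatives of $\delta_0$. So $\mu_l=c_l\delta_0$, with $c_l$ of unknown sign for now. After shrinking $D$, all $\sigma_i$ are finite signed measures.

### 6.2. One sheet with measure data

Write $p_\sigma(x)=\int\log\frac1{|x-y|}\,d\sigma(y)$ and $\Theta(\xi)=\frac{Q^2}{2\pi}\mathsf g$. We use the standard interior estimates for $W^{2,2}$ solutions of an elliptic equation $\operatorname{div}\operatorname{div}(\mathsf AD^2z)=\operatorname{div}\operatorname{div}M$ [M, Ch. 6]:

- if $\mathsf A$ is continuous and $M\in L^q$, $2\le q<\infty$, then $z\in W^{2,q}_{\rm loc}$;
- if $\mathsf A,M\in C^{0,1/2}$, then $z\in C^{2,1/2}_{\rm loc}$.

**Lemma 6.** *Near $0$, each $u_i$ lies in $W^{2,q}$ for all $q<\infty$, and almost everywhere*
$$D^2u_i=-\Theta(\nabla u_i)\,p_{\sigma_i}+R_i, \tag{12}$$
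*where $R_i$ is bounded, and is continuous at every point that is not an atom of $\sigma_i$.*

*Proof.* Drop the index, and work on a disc where $|\nabla u|\le\theta$, with $\theta$ small. We have $\sigma=-\frac1{2\pi}\Delta p_\sigma$, and $p_\sigma\in L^q_{\rm loc}$ for all finite $q$.

By mollification, (10) holds for compactly supported test functions in $C^1\cap W^{2,2}$. On any small disc of radius $r$, test with $\eta_r(u-\ell)$, where $\ell$ is the averaged affine approximation of $u$. The gradient of this function is at most $C\theta$. The Sobolev–Poincaré and Young inequalities give, with $\langle\cdot\rangle_r$ denoting averages,
$$\langle|D^2u|^2\rangle_{r/2}\le C\theta\,\langle|D^2u|^2\rangle_r+C_\theta\langle|D^2u|\rangle_r^2+C_\theta\langle1+p_\sigma^2\rangle_r .$$
For small $\theta$, the Gehring–Giaquinta–Modica lemma [G, Proposition V.1.1] yields $D^2u\in L^q_{\rm loc}$ for some $q>2$. If $2<q<4$, then $\operatorname{div}B\in W^{-1,q/2}\subset W^{-2,2q/(4-q)}$ locally, so the exponent improves to $2q/(4-q)$. Iterating gives every finite exponent. In particular $\nabla u\in C^{0,3/4}$ and $B\in L^4$.

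Restrict $\sigma$ to this smaller disc, which changes $p_\sigma$ there by a harmonic function. Write $\mathsf A(y)$ and $\Theta(y)$ for the values at $\nabla u(y)$. The operator frozen at $y$ is $\frac1{2Q}(\mathsf g^{-1}:D^2)^2$. Its fundamental solution is
$$\Gamma_y(x)=\frac{Q^2}{4\pi}|x|_{\mathsf g}^2\log|x|_{\mathsf g},\qquad\text{with}\qquad D^2\Gamma_y(x)=\Theta(y)\log|x|+k_y(x).$$
Here $k_y$ is $0$-homogeneous, smooth off $0$, and bounded uniformly in $y$.

Set $\Pi(x)=\int\Gamma_y(x-y)\,d\sigma(y)$. Then $\operatorname{div}\operatorname{div}(\mathsf AD^2\Pi)=\sigma+\operatorname{div}\operatorname{div}M$, where
$$M(x)=\int(\mathsf A(x)-\mathsf A(y))D^2\Gamma_y(x-y)\,d\sigma(y).$$
We have $\mathsf A\in C^{0,3/4}$, $|D^2\Gamma_y|\le C(1+|\log|x||)$ and $|D^3\Gamma_y|\le C/|x|$. So the integrand is $C^{0,1/2}$ in $x$, uniformly in $y$, and $M\in C^{0,1/2}$.

Also, $\operatorname{div}B$ is the Laplacian of a function in $W^{1,4}\subset C^{0,1/2}$. Hence $u-\Pi\in C^{2,1/2}_{\rm loc}$. Now (12) holds with
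$$R(x)=D^2(u-\Pi)(x)+\int(\Theta(y)-\Theta(x))\log|x-y|\,d\sigma(y)+\int k_y(x-y)\,d\sigma(y).$$
The first integral has a continuous kernel. The second is bounded, and it is continuous at non-atoms by dominated convergence. ∎

If $N=1$, then $\sigma_1=0$ and $u_1\in C^{2,1/2}$. Schauder bootstrapping in (10) gives smoothness. This proves the last assertion of (c).

### 6.3. Contact forces are repulsive

**Lemma 7.** *If $l$ is isolated, then $c_l\ge0$.*

*Proof.* Suppose $c=c_l<0$. Lift all sheets above $l$ by $t\eta_\rho$. The first variations of $A$ and $V$ under this lifting tend to zero with $\rho$. So for a fixed small $\rho$ and all small $t>0$, the lifting changes $G$ by at most $ct/2$.

The lifting separates sheets $l$ and $l+1$ and may violate (T). Let $n=g-g(\Sigma)$ if these sheets lie in the same component of $\Sigma$, and $n=g-g(\Sigma)+1$ otherwise. Joining them by $n$ necks produces a surface of total genus $g$ with connected image. If $n=0$, we already contradict (3). For $n\ge1$ we insert the necks at a cost that is an arbitrarily small multiple of $t$.

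*Blow-up.* For small $d$ put
$$L=\log(1/d),\qquad\varepsilon=d^2L,\qquad U_i(y)=u_i(dy)/\varepsilon.$$
The functions $y\mapsto L^{-1}\log\frac1{|dy-z|}$ are bounded in $L^4_{\rm loc}$, uniformly in $z\in D$. As $d\to0$ they converge in $L^4_{\rm loc}$ to $1$ if $z=0$, and to $0$ otherwise. By (12) and dominated convergence,
$$U_i\to\kappa_i|y|^2\quad\text{in }W^{2,4}_{\rm loc},\qquad\kappa_i=-\frac{\sigma_i(\{0\})}{4\pi}.$$
Write $+$ for the index $l+1$ and $-$ for the index $l$. Since the sheets are ordered, $\kappa_+\ge\kappa_-$.

*Model profiles.* Fix $\delta>0$. For large $R$, choose points $y_1,\dots,y_n$ on a circle centred at $0$, at distance more than $2R$ from each other and from $0$. Put
$$\psi(y)=\sum_j\eta_R(y-y_j)\log\frac{|y-y_j|}R\le0 .$$
Laplacians below are taken pointwise, away from the $y_j$. We have $\int\Delta\psi=-2\pi n$, and $\int|\Delta\psi|^2\le Cn/R^2<\delta$ for $R$ large.

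By a logarithmic cutoff, we can make $\kappa_\pm|y|^2$ equal to the constant $\kappa_\pm|y_j|^2$ near each $y_j$. The change has arbitrarily small support and $W^{2,2}$ norm. Absorb this change into $\psi$. We obtain functions $w_\pm=\kappa_\pm|y|^2\pm\psi_\pm$, with $\psi_\pm\le0$ compactly supported, such that
$$\int|\Delta\psi_\pm|^2<\delta,\qquad w_\pm=\pm\log|y-y_j|+b_\pm\quad\text{near }y_j .$$
The constants $b_\pm$ do not depend on $j$. Moreover,
$$\sum_\pm\int\big(|\Delta w_\pm|^2-16\kappa_\pm^2\big)\le2\delta-16\pi n(\kappa_+-\kappa_-)\le2\delta. \tag{13}$$

*The competitor.* Choose the lifting height $t$ by
$$t+\varepsilon(b_+-b_-)=2\varepsilon\log(2d/\varepsilon),\qquad\text{so that }t=(2+o(1))\,\varepsilon L.$$
Let $\chi$ be a fixed cutoff equal to $1$ near the $y_j$ and supported where $\psi_\pm\le-1$. In the lifted configuration, replace $U_\pm$ by
$$w_\pm+(1-\chi)(U_\pm-\kappa_\pm|y|^2).$$
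Near $x_j=dy_j$, the two sheets are now $z_0\pm\varepsilon\log(2|x-x_j|/\varepsilon)$ for a common $z_0$. Using a cutoff on a fixed annulus in the variable $y$, replace them near $x_j$ by the catenoid
$$z_0\pm\varepsilon\operatorname{arcosh}(|x-x_j|/\varepsilon).$$
Since $\varepsilon/d\to0$, the rescaled error on this annulus tends to zero in $C^2$.

For small $d$, these changes only lower the upper sheet and raise the lower one. Since $t/\varepsilon\to\infty$, the two sheets meet only along the waists of the catenoids. The result is a touching surface: use (2), but leave the disjoint lifted sheets $l,l+1$ unshifted and shift the others away from them, and then insert the same necks. It satisfies (T), since all other pairs still touch over $0$.

*Cost.* Outside the catenoids, on which $H=0$, the slopes in the modified region tend to zero. Since $\varepsilon^2/d^2=\varepsilon L$, inequality (13) shows that inserting the necks increases $W$ by at most $\frac14\varepsilon L(2\delta+o(1))$. By Cauchy–Schwarz, $\int H$ changes by $O(\varepsilon)$. Area and volume change by $O(d^2)$. In total, $G$ changes by at most
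$$\varepsilon L\big(c+\delta/2+o(1)\big).$$
For $\delta<|c|$ and small $d$ this is negative, which contradicts (3). ∎

### 6.4. Continuity of the curvature

All $\mu_l$ are now nonnegative. Choose a smooth cutoff $0\le\zeta\le1$, equal to $1$ near $0$ and supported in a small disc where (12) holds. Put
$$p_l=p_{\zeta\mu_l},\qquad K_l=\operatorname{spt}(\zeta\mu_l),\qquad z_l=u_{l+1}-u_l.$$
The difference $p_l-\zeta p_{\mu_l}$ has a continuous kernel. So (11) and (12) give
$$\zeta D^2u_i=\Theta(\nabla u_i)(p_i-p_{i-1})+\tilde R_i, \tag{14}$$
where $\tilde R_i$ has the same properties as $R_i$. On $K_l$ we have $z_l=0$ and $\nabla z_l=0$, so $\Theta(\nabla u_l)=\Theta(\nabla u_{l+1})$ there.

*Step 1: the potentials are bounded.* Let $\rho_r(y)=\frac2{\pi r^2}\log^+(r/|y|)$, a radial probability density, and put $p_l^r=\rho_r*p_l$. For $x\in K_l$, Green's formula gives
$$\frac{r^2}4(\rho_r*\Delta z_l)(x)=\frac1{2\pi r}\int_{\partial D_r(x)}z_l\ge0 .$$
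Insert (14), and freeze $\zeta$ and $\Theta$ at $x$. The error from freezing is $O(r^{3/4}|\log r|)$. We obtain
$$2p_l^r\le p_{l-1}^r+p_{l+1}^r+C\quad\text{on }K_l, \tag{15}$$
with $C$ independent of $r$.

Let $M_l=\sup_{\mathbb R^2}p_l^r$. It is finite, and it is nonnegative because the disc is small. If $K_l\neq\emptyset$, then $p_l^r$ is harmonic outside the $r$-neighbourhood of $K_l$ and tends to $-\infty$ at infinity. Also $|\nabla p_l^r|\le C/r$. The maximum principle gives $M_l\le\sup_{K_l}p_l^r+C$. With (15),
$$2M_l\le M_{l-1}+M_{l+1}+C,\qquad M_0=M_N=0 .$$
This inequality is trivial if $K_l=\emptyset$. Hence $M_l\le CN^2$ for all $l$. Letting $r\to0$ shows that each $p_l$ is bounded above.

In particular, where $\zeta=1$, the $\mu_l$ have no atoms. There the $\tilde R_i$ are continuous, the $K_l$ have no isolated points, and the $D^2u_i$ are bounded. We now work in the interior of $\{\zeta=1\}$.

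*Step 2: an identity on the contact set.* Put $s_l=p_{l+1}-2p_l+p_{l-1}$. Every point is a Lebesgue point of a locally bounded superharmonic function. So at each $x\in K_l$, the bounded function $D^2z_l$ has the Lebesgue value
$$X=\Theta(x)s_l(x)+\tilde R_{l+1}(x)-\tilde R_l(x).$$
It follows that $z_l(x+y)=\frac12y\cdot Xy+o(|y|^2)$. Since $z_l\ge0$ and $x$ is a non-isolated zero of $z_l$, the matrix $X$ is positive semidefinite and singular. Therefore
$$s_l=-\lambda_{\min}\Big(\Theta^{-1/2}(\tilde R_{l+1}-\tilde R_l)\Theta^{-1/2}\Big)\quad\text{on }K_l .$$
So the restriction of $s_l$ to $K_l$ is continuous.

*Step 3: the potentials are continuous.* Fix $x_0$, and put
$$\omega_l=\limsup_{x\to x_0}p_l(x)-p_l(x_0)\in[0,\infty).$$
If $x_0\notin K_l$, then $\omega_l=0$. If $x_0\in K_l$, the continuity principle for logarithmic potentials [R, Theorem 3.1.3] says that the upper limit is unchanged when $x$ is restricted to $K_l$. On $K_l$ we have $2p_l=p_{l-1}+p_{l+1}-s_l$. By Step 2, in both cases,
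$$2\omega_l\le\omega_{l-1}+\omega_{l+1},\qquad\omega_0=\omega_N=0 .$$
A nonnegative convex sequence that vanishes at both ends is zero. Since each $p_l$ is lower semicontinuous, it is continuous at $x_0$. By (14), every $u_i$ is $C^2$ near $0$.

Finally, locally bounded superharmonic functions lie in $W^{1,2}_{\rm loc}$. Hence $\sigma_i\in W^{-1,2}$ near $0$. In (10) we now have $\mathsf A(\nabla u_i)\in C^1$ and $B_i\in L^\infty$. Difference quotients give $u_i\in W^{3,2}$ near $0$. This proves (c) and completes the proof of the Theorem. ∎

## References

[BK] M. Bauer, E. Kuwert, *Existence of minimizing Willmore surfaces of prescribed genus*, Int. Math. Res. Not. (2003), 553–576.

[BLS] K. Brazda, L. Lussardi, U. Stefanelli, *Existence of varifold minimizers for the multiphase Canham–Helfrich functional*, Calc. Var. 59 (2020), no. 93.

[CF] L. Caffarelli, A. Friedman, *The obstacle problem for the biharmonic operator*, Ann. Scuola Norm. Sup. Pisa (4) 6 (1979), 151–184.

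[CL] M. Cicalese, G. P. Leonardi, *A selection principle for the sharp quantitative isoperimetric inequality*, Arch. Ration. Mech. Anal. 206 (2012), 617–643.

[E] S. Eichmann, *Lower semicontinuity for the Helfrich problem*, Ann. Global Anal. Geom. 58 (2020); arXiv:1908.11738.

[F] J. Frehse, *On the regularity of the solution of the biharmonic variational inequality*, Manuscripta Math. 9 (1973), 91–103.

[G] M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton, 1983.

[H] J. Hutchinson, *Second fundamental form for varifolds and the existence of surfaces minimising curvature*, Indiana Univ. Math. J. 35 (1986), 45–71.

[KMR] L. Keller, A. Mondino, T. Rivière, *Embedded surfaces of arbitrary genus minimizing the Willmore energy under isoperimetric constraint*, Arch. Ration. Mech. Anal. 212 (2014), 645–682.

[KM] R. Kusner, P. McGrath, *On the Canham problem: bending energy minimizers for any genus and isoperimetric ratio*, Arch. Ration. Mech. Anal. 247 (2023), no. 10.

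[L] J. Langer, *A compactness theorem for surfaces with $L_p$-bounded second fundamental form*, Math. Ann. 270 (1985), 223–234.

[M] C. B. Morrey, *Multiple Integrals in the Calculus of Variations*, Springer, 1966.

[MR] S. Müller, M. Röger, *Confined structures of least bending energy*, J. Differential Geom. 97 (2014), 109–139.

[MS1] A. Mondino, C. Scharrer, *Existence and regularity of spheres minimising the Canham–Helfrich energy*, Arch. Ration. Mech. Anal. 236 (2020), 1455–1485.

[MS2] A. Mondino, C. Scharrer, *A strict inequality for the minimization of the Willmore functional under isoperimetric constraint*, Adv. Calc. Var. 16 (2023), 529–540.

[R] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge, 1995.

[RR] M. Röger, F. Rupp, *Elastic bilayer membranes under confinement: existence, regularity, and rigidity*, arXiv preprint, June 2025.

[RS] F. Rupp, C. Scharrer, *Li–Yau inequalities for the Helfrich functional and applications*, Calc. Var. 62 (2023), no. 45.

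[Sc1] C. Scharrer, *Embedded Delaunay tori and their Willmore energy*, Nonlinear Anal. 223 (2022), 113010.

[Sc2] C. Scharrer, *Properties of surfaces with spontaneous curvature*, arXiv:2310.19935.

[Si] L. Simon, *Existence of surfaces minimizing the Willmore functional*, Comm. Anal. Geom. 1 (1993), 281–326.

[Sy] J. Schygulla, *Willmore minimizers with prescribed isoperimetric ratio*, Arch. Ration. Mech. Anal. 203 (2012), 901–941.
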